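\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\pcom}{_{p}^{\wedge}}
\newcommand{\map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\numberwithin{equation}{section}

\title[Cohomological uniqueness of classifying spaces]
{Classifying spaces of simply connected compact Lie groups are determined by their mod $p$ cohomology}
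\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a compact connected Lie group and let $X$ be a $p$-complete space with the same mod $p$
cohomology as $BG$, as an algebra over the Steenrod algebra. If $G$ is simply connected, we prove
that $X\simeq BG\pcom$ at every prime. If $p$ is odd and $G$ is arbitrary, we prove that
$X\simeq (BG')\pcom$ for a compact connected Lie group $G'$ locally isomorphic to $G$.
\end{abstract}

\maketitle

\section{Introduction}

How little does one need to know about a space in order to recognize it as the classifying space of
a compact Lie group? For classifying spaces of $p$-compact groups \cite{DW3} the answer is known.
After a series of results on individual groups, among them the theorem of Vavpeti\v c and Viruel on
$Sp(n)$ \cite{VV1}, the classification \cite{AGMV,AG,M} showed that a connected $p$-compact group is
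determined by its maximal torus normalizer.

The subject began with a stronger expectation, in which the loop space is not assumed to be finite.
It goes back to Dwyer, Miller and Wilkerson, and is recorded in \cite[Conjecture 4.4]{N2} and
\cite{VV2}.

\begin{Conj}\label{conj}
For a compact connected Lie group $G$, the only $p$-complete space whose mod $p$ cohomology is
isomorphic to $H^*(BG;\F_p)$ as an algebra over the Steenrod algebra is $BG\pcom$.
\end{Conj}

This was proved for $SU(2)$ and $SO(3)$, and at primes not dividing the order of the Weyl group, in
\cite{DMW1,DMW2}, and for many groups without $p$-torsion in \cite{N1}. It holds whenever
$H^*(BG;\F_p)$ is polynomial on generators of degree at least $3$ (\cite{N3},
\cite[Theorem 1.5]{AG}). In general it needs a correction, because $S^1\times SU(p^2)$ and
$(S^1\times SU(p^2))/(\Z/p)$ have inequivalent $p$-completed classifying spaces with the same
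cohomology \cite[\S1]{AG}. Outside the polynomial case it was known for isolated groups, such as
$F_4$ at $p=3$ \cite{V} and $PU(p)$ \cite{BV,VV2}.

The classification does not settle the matter, since there is no evident reason why a space with
the cohomology of $BG$ should have an $\F_p$-finite loop space. For disconnected groups this fails:
$B\Z/p^2$ and $S^1\times\mathbb CP^\infty$ have the same cohomology. We prove the conjecture for all
simply connected groups, and its corrected form for all connected groups at odd primes.

\begin{Thm}\label{main}
Let $G$ be a compact connected Lie group and let $X$ be a $p$-complete space with
$H^*(X;\F_p)\cong H^*(BG;\F_p)$ as algebras over the Steenrod algebra.
\begin{enumerate}
\item If $G$ is simply connected, then $X\simeq BG\pcom$.
\item If $p$ is odd, then $X\simeq (BG')\pcom$ for a compact connected Lie group $G'$ locally
isomorphic to $G$. If $G$ has trivial center, one can take $G'=G$.
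\end{enumerate}
\end{Thm}
\begin{proof}
Section \ref{finite} gives a criterion for $\Omega X$ to be $\F_p$-finite (Theorem \ref{criterion}).
It has two hypotheses. One is a bound on Castelnuovo--Mumford regularity, which depends only on
cohomology and holds by a theorem of Symonds. The other is the existence of a class that plays the
role of the class of a point in $G/T$. Section \ref{flags} explains how to produce this class. We
construct it, together with a maximal torus and a Weyl group for $X$, in Section \ref{odd} for $p$
odd and in Section \ref{two} for $p=2$. The classification then identifies $X$.
\end{proof}

The theorem covers $E_6$, $E_7$, $E_8$ and all spin groups at all primes, and all $PU(n)$ at odd
primes. The proof uses no presentation of $H^*(BG;\F_p)$ for these groups. We do not treat groups
that are not simply connected at $p=2$. Putting all primes together gives an integral statement.

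\begin{Thm}\label{genus}
Let $G$ be a simply connected compact Lie group and let $X$ be a simply connected CW-complex of
finite type. If $H^*(X;\F_p)\cong H^*(BG;\F_p)$ over the Steenrod algebra for every $p$, then
$\Omega X$ is a finite loop space and $X$ lies in the adic genus of $BG$.
\end{Thm}

{\bf Notation.} We write $H^*Y$ and $C^*Y$ for cohomology and cochains with coefficients in $\F_p$.
The letter $T$ denotes a torus of rank $r$, with $p$-adic lattice $L=\pi_2BT\pcom$ and subgroup
$V=L/p$ of elements of order at most $p$. We put $S=H^*BT$, $\hat S=H^*(BT;\Z_p)$ and $\cS=C^*BT$.
Elements of $S^2=V^*$ are called linear forms. Fiber products of spaces, and tensor products and
$\Hom$ over cochain algebras, are derived. The letters $G$ and $X$ keep the meaning they have in
Theorem \ref{main}, and $T_G$, $L_G$, $W_G$ are the maximal torus, $p$-adic lattice and Weyl group
of $G$.

\section{The dictionary}\label{dict}

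This section fixes the language and lists the general results that we use.

\begin{itemize}
\item {\bf Spaces \cite{Mo,Lu}:} Until Section \ref{loop} spaces are $p$-profinite, and Lie groups
are tacitly completed. Nothing is lost, as $X$ is simply connected of finite type. In this setting
cohomology isomorphisms are equivalences. The Eilenberg--Moore equivalence
$C^*(Y_1\times_YY_2)\simeq C^*Y_1\otimes_{C^*Y}C^*Y_2$ and Lannes' isomorphism
$H^*\map(BE,Y)\cong T_EH^*Y$ \cite{L}, for $E$ elementary abelian, hold without further hypotheses.
A connected $Y$ is called \emph{$p$-compact} if $H^*\Omega Y$ is finite. Its maximal tori, Weyl
group and identity component are then those of the $p$-compact group $\Omega Y$.

\item {\bf Spaces with a torus:} Let $Y$ be connected and let $i\colon BT\to Y$ be a map. For
$E\le V$ let $Y_E$ be the component of $i|_{BE}$ in $\map(BE,Y)$. We call $(Y,i)$ a \emph{space
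with a torus} if $H^*Y$ is Noetherian and $S$ and all $H^*Y_E$ are finite $H^*Y$-modules. The group
$BE$ acts on $Y_E$, and $i$ lifts to an equivariant map $i_E\colon BT=(BT)_E\to Y_E$. One has
$(Y_E)_{E'}\simeq Y_{E+E'}$ \cite{DW2} and $(BG)_E\simeq BC_G(E)$ \cite{DZ}. The algebras $H^*Y_E$,
with their restriction maps and coactions, depend only on $H^*Y\to H^*BV$.

\item {\bf Weyl groups:} Let $W(Y)\le\Aut(L)$ and $\bar W(Y)\le\Aut(V)$ be the stabilizers of the
homotopy classes of $i$ and $i|_{BV}$. If $Y_V$ is $p$-compact with maximal torus $i_V$, there is an
exact sequence
\begin{equation}\label{weyl}
1\to W(Y_V)\to W(Y)\to\bar W(Y)\to1 .
\end{equation}
The kernel is found by applying $\map(BV,-)$. For surjectivity, each $\bar w\in\bar W(Y)$ gives a
second maximal torus $\map(BV,BT)_{\bar w}\to Y_V$ over $i$, and maximal tori are conjugate
\cite{DW3}.

\item {\bf Localization \cite{DW1}:} Let $N$ be a union of finitely generated unstable $S$-modules.
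The map from $N$ to the component of $T_EN$ at the inclusion $E\le T$ becomes an isomorphism after
inverting the linear forms that are nonzero on $E$. (The reference treats $H^*BV$, which is finite
free over $S$.)

\item {\bf Regularity \cite{S}:} For a connected Noetherian graded algebra $H$, let $\reg H$ be the
largest $a+b$ such that the local cohomology group $H^a_{H^{>0}}(H)$ is nonzero in degree $b$.
Symonds proved that $\reg H^*BK\le-\dim K$ for every compact Lie group $K$.

\item {\bf Duality} (compare \cite{DGI}){\bf:} Let $R=C^*Y$ with $H=H^*Y$ connected and Noetherian.
For an $R$-module $N$, the shift $N[m]$ lowers cohomological degrees by $m$, $N^\vee$ is the
$\F_p$-dual, and $\Gamma N$ is the derived $H^{>0}$-torsion, given by a stable Koszul complex. Put
$$\omega_Y=(\Gamma R)^\vee,\qquad DN=\Hom_R(N,\omega_Y)=(\Gamma N)^\vee .$$
\begin{enumerate}
\item[(D1)] By the local cohomology spectral sequence, $\omega_Y$ lies in degrees $\ge-\reg H$. By
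the K\"unneth spectral sequence, so does $\omega_Y\otimes_RC^*Y'$ for every $Y'\to Y$.
\item[(D2)] $D\omega_Y=\Hom_R(\Gamma R,\Gamma R)\simeq R$, and $D(C^*Y')\simeq\omega_{Y'}$ if
$H^*Y'$ is finite over $H$. Moreover $\omega_{Y\times Y'}\simeq\omega_Y\otimes\omega_{Y'}$,
$\omega_{BE}\simeq C^*BE$ and $\omega_{BT}\simeq\cS[-r]$.
\item[(D3)] $\omega_Y$ is finitely built from $R$-modules whose cohomology is injective over $H$.
Indeed, since $R$ is commutative, a Noether normalization $P\subset H$ on even generators is
realized by a map of associative algebras $P\to R$. Then $\omega_Y$ is a shift of $\Hom_P(R,P)$, and
$P$ has a finite injective resolution.
\end{enumerate}

\item {\bf Classification \cite{AGMV,AG}:} A connected $p$-compact group is determined by its
reflection group $(W,L)$ if $p$ is odd. The same holds among simply connected $2$-compact groups. A
connected $2$-compact group in which $V$ is central is the product of $Sp(1)^n$ and a torus. A finite
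$\Z_2$-reflection group with $L=\sum_{w}(1-w)L$ is a product of reflection groups of simply
connected simple Lie groups other than $Sp(m)$, and of copies of that of $DI(4)$.
\end{itemize}

\section{Finiteness of the loop space}\label{finite}

In this section we prove the criterion on which the paper rests. Let $(Y,i)$ be a space with a torus
and put
$$A_Y=BT\times_YBT .$$
For $Y=BG$ this is the Borel construction of $T$ acting on $G/T$. For $s\in S$ we write $s'$ and $s$
for its pullbacks along the first and second projection, and we use the second projection to make
$H^*A_Y$ an $S$-module.

Let $A_Y^V\subset\map(BV,A_Y)$ consist of the components on which the second projection is the
inclusion. It is a disjoint union of \emph{pieces} indexed by $\bar W(Y)$, and the identity piece is
$A_{Y_V}$. The Eilenberg--Moore filtration exhibits $H^*A_Y$ as a union of finitely generated
unstable $S$-modules \cite{R}. By the localization theorem,
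\begin{equation}\label{generic}
H^*A_Y\to H^*A_Y^V\ \text{ is an isomorphism modulo $S$-torsion.}
\end{equation}

We call $Y_V$ \emph{small} if it is $p$-compact with maximal torus $i_V$ and its identity component
is the product of $Sp(1)^n$ and a torus. As $V$ is central, $n=0$ when $p$ is odd. Let
$\pm2t_1,\dots,\pm2t_n$ be its roots. The component of $A_{Y_V}$ containing the diagonal has
cohomology $S[t'_1,\dots,t'_n]/(t_j'^2-t_j^2)$. Let $\Delta\in H^*A_{Y_V}$ be $\prod_j(t_j'+t_j)$ on
that component and zero on the others. Then $(s'-s)\Delta=0$ for all $s\in S$.

\begin{Defi}
Let $Y_V$ be small and let $\Phi$ be a finite family of nonzero linear forms. For $E\le V$ let
$\Phi_E$ be the subfamily vanishing on $E$, let $e_E$ be its product, and put
$d_E=r+2n+2|\Phi_E|$. A \emph{diagonal class of type $\Phi$} is a homogeneous class
$\xi\in H^*A_Y$ which restricts to $(\prod_{\alpha\in\Phi}\alpha)\Delta$ on the identity piece of
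$A_Y^V$ and to zero on the other pieces.
\end{Defi}

\begin{Thm}\label{criterion}
Suppose that $Y_V$ is small and that $Y$ has a diagonal class of type $\Phi$. Then
$\reg H^*Y_E\ge-d_E$ for every $E\le V$. If equality holds for every $E$, then $Y$ is $p$-compact.
\end{Thm}

Write $R=C^*Y$ and $M_Y=\omega_Y\otimes_R\cS$. Applying $D$ to $R\to\cS$ gives a trace
$\tau\colon\cS[-r]\to\omega_Y$, and hence an $\cS$-linear map
$$\textstyle\int_Y=\tau\otimes1\colon\ C^*A_Y[-r]=\cS\otimes_R\cS[-r]\longrightarrow M_Y .$$
We need two lemmas about it. Let $F$ be the fiber of $i$.

\begin{Lem}\label{perfect}
If $\cS$ is a perfect $R$-module, then $Y$ is $p$-compact and $M_Y$ is free of rank one. If moreover
the restriction of $a\in H^*A_Y$ spans a one-dimensional ideal of $H^*F$, then $\int_Ya$ generates
$M_Y$.
\end{Lem}
\begin{proof}
The cohomology of $C^*F=\cS\otimes_R\F_p$ is finite, hence so is $H^*\Omega Y$. Tensoring
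$\cS[-r]\simeq\Hom_R(\cS,\omega_Y)$ with $\F_p$ shows that the map
$$H^*F\to\Hom(H^*F,H^*(\omega_Y\otimes_R\F_p)),\qquad a\mapsto\textstyle(b\mapsto\int ab),$$
is bijective. So $M_Y\otimes_\cS\F_p=\omega_Y\otimes_R\F_p$ is one-dimensional, and $\int$ is nonzero
on every nonzero ideal. As $M_Y$ is bounded below, Nakayama's lemma gives both claims.
\end{proof}

\begin{Lem}\label{etale}
Let $E\le V$ and let $\q$ be a graded prime of $S$ containing no linear form that is nonzero on $E$.
There are an idempotent $\epsilon\in(H^*A_Y)_\q$ restricting to $1$ on $A_{Y_E}$ and an equivalence
$\theta\colon(M_{Y_E})_\q\to(M_Y)_\q$ such that
$$\textstyle\theta\int_{Y_E}(a|_{A_{Y_E}})=\int_Y\epsilon a\qquad\text{for all }a\in H^*A_Y.$$
\end{Lem}
\begin{proof}
Put $H=H^*Y$, $H'=H^*Y_E$ and $R'=C^*Y_E$. Let $\cB$ be the localization of $R'$ at the preimage of
$\q$. The functor $T_E$ is exact and preserves tensor products, so it commutes with $\Tor$. The
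localization theorem gives
$$\Tor^H_*(H',S)_\q\cong\prod_\nu\Tor_*^{H'}(T_{E,\nu}H',S)_\q ,$$
where $\nu$ runs through the lifts of $i|_{BE}$ to $Y_E$. For $\nu=i_E|_{BE}$ we have
$T_{E,\nu}H'=H'$. The corresponding factor is $S_\q$, and the projection onto it is the
multiplication map.

Change rings to the graded residue field of $\q$. We find that the point defined by $H'\to S$ is a
reduced isolated point of the fiber of $H\to H'$, and that the higher $\Tor$ groups vanish there. By
the local criterion for flatness, $H^*\cB$ is flat and unramified over $H$. So there is an idempotent
$\epsilon\in H^0(R'\otimes_R\cB)$ such that multiplication identifies $\epsilon(R'\otimes_R\cB)$ with
$\cB$. Then $\epsilon(N\otimes_R\cB)\simeq N\otimes_{R'}\cB$ for every $R'$-module $N$.

Consider the natural map
$$\Hom_R(R',I)\otimes_R\cB\to\Hom_R(R',I\otimes_R\cB)=\Hom_\cB(R'\otimes_R\cB,I\otimes_R\cB).$$
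If $H^*I$ is injective, then so is $H^*I\otimes_HH^*\cB$, by flatness. Both sides then have
cohomology $\Hom_H(H',H^*I)\otimes_HH^*\cB$, since $H'$ is finite over $H$. By (D3) the map is an
equivalence for $I=\omega_Y$, where the left side is $\omega_{Y_E}\otimes_R\cB$. Passing to the
summands cut out by $\epsilon$, we see that the trace $\omega_{Y_E}\to\omega_Y$ induces an
equivalence $\omega_{Y_E}\otimes_{R'}\cB\simeq\omega_Y\otimes_R\cB$. Tensoring over $\cB$ with
$\cS_\q$ gives $\theta$. The formula holds because $\tau$ factors through this trace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
\emph{Step 1: centralizers have diagonal classes.} Let $\xi$ be the given class and let $E\le V$.
Let $e'$ be the product of the forms in $\Phi$ that are nonzero on $E$. Choose a homogeneous
functional $f$ on $H^*BE$ with $f(e'|_E)=1$. Let $m$ be the action of $BE$ on $A_{Y_E}$, and put
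$\xi_E=(f\otimes1)m^*(\xi|_{A_{Y_E}})$. On the identity piece $m^*\Delta=1\otimes\Delta$, and
$m^*\alpha=\alpha|_E\otimes1+1\otimes\alpha$ for linear forms $\alpha$. Hence $\xi_E$ is a diagonal
class of type $\Phi_E$ for $Y_E$. Put
$$\textstyle M_E=M_{Y_E},\qquad u_E=\int_{Y_E}\xi_E\in H^{d_E}M_E .$$

\emph{Step 2: comparison.} Let $E'=E\oplus E_1$, and apply Lemma \ref{etale} to $Y_E$ and $E_1$. The
equalities $\epsilon\xi_E=\xi_E$ and $\xi_E|_{A_{Y_{E'}}}=(e_E/e_{E'})\xi_{E'}$ hold on every piece.
By \eqref{generic} they hold modulo torsion. Therefore
\begin{equation}\label{compare}
u_E=(e_E/e_{E'})\,\theta(u_{E'})\quad\text{modulo $S$-torsion.}
\end{equation}
The module $\cS$ is finite free over the cochains of the universal cover of $Y_V$. These cochains are
perfect over $C^*Y_V$, since $\pi_1Y_V$ is a finite $p$-group. By Lemma \ref{perfect}, $u_V$ freely
generates $M_V$. Taking $E'=V$ and $\q=0$ in \eqref{compare} gives $u_E\ne0$, and (D1) gives
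$\reg H^*Y_E\ge-d_E$.

Now assume equality for all $E$, so that $M_E$ lies in degrees $\ge d_E$. We prove by downward
induction on $E$ that $\cS$ is perfect over $C^*Y_E$. By Lemma \ref{perfect} this implies that $u_E$
freely generates $M_E$, and for $E=0$ it proves the theorem. Fix $E\ne V$. From here on we write
$R,\omega,M,u,d$ for $C^*Y_E,\omega_{Y_E},M_E,u_E,d_E$.

\emph{Step 3: a retraction transverse to $E$.} Choose a subtorus $T_1\le T$, of rank $r_1\ge1$, whose
subgroup $V_1$ of elements of order at most $p$ is a complement to $E$. Put $\cS_1=C^*BT_1$ and
$M_1=M\otimes_\cS\cS_1$. Let $Q$ be the cofiber of $u\colon\cS_1[-d]\to M_1$. By (D1) it lies in
degrees $\ge d-1$.

Let $\q\ne S^{>0}$ be a graded prime containing the kernel of $S\to H^*BT_1$. The common kernel $E_1$
of the linear forms in $\q$ is a nonzero subgroup of $V_1$. Put $E'=E\oplus E_1$. By induction and
Lemma \ref{etale}, $M_\q$ is free on $\theta(u_{E'})$. The factors of $e_E/e_{E'}$ are nonzero on
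$E_1$, so they are units in $S_\q$. By \eqref{compare}, $u$ generates $M_\q$. Hence $Q_\q=0$ for all
such $\q$, which means that $\Gamma Q=Q$. By (D2),
$$\Hom_{\cS_1}(Q,\cS_1)\simeq Q^\vee[r_1].$$
The connecting map $Q\to\cS_1[1-d]$ therefore lies in the dual of $H^{d-1-r_1}Q=0$. So there is an
$\cS_1$-linear map $\rho_1\colon M_1\to\cS_1[-d]$ with $\rho_1(u)=1$.

\emph{Step 4: a retraction over $T$.} We use the central action, in the spirit of \cite{BH}. The
action and the projection $BE\times Y_E\to Y_E$ differ by a self-equivalence of the source. By (D2)
the pullback of $\omega$ along the projection is $\omega_{BE\times Y_E}$, which is invariant under
self-equivalences. So the two pullbacks of $\omega$ are equivalent.

Put $\mathcal C=C^*(BE\times BT_1)$, an $\cS$-algebra by the inclusion $E\times T_1\le T$. Restricting
the last equivalence gives
$$M\otimes_\cS\mathcal C\simeq C^*BE\otimes M_1 .$$
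After composing with an automorphism of $M_1$, we may assume that this is the identity over $BT_1$.
Then $1\otimes\rho_1$ gives an $\cS$-linear map $M\to\mathcal C[-d]$ sending $u$ to $1$. Since
$E\times T_1$ contains $V$, the $S$-module $H^*\mathcal C$ is free on a basis containing $1$. So $\cS$
is a retract of $\mathcal C$, and we obtain an $\cS$-linear map $\rho\colon M\to\cS[-d]$ with
$\rho(u)=1$.

\emph{Step 5: perfectness.} Every $R$-module is a filtered colimit of perfect ones. So
$\xi_E\in H^*(\cS\otimes_R\cS)$ lifts to a class $\tilde\xi\in H^*(\cS\otimes_RP)$ for some map
$P\to\cS$ with $P$ perfect. Omitting shifts, consider the $R$-linear composite
$$\cS\xrightarrow{\ \cdot\tilde\xi\ }\cS\otimes_RP\xrightarrow{\ \tau\otimes1\ }\omega\otimes_RP
\longrightarrow M\xrightarrow{\ \rho\ }\cS .$$
It sends $s\in S$ to $\rho\int s'\xi_E$. By \eqref{generic} the class $(s'-s)\xi_E$ is $S$-torsion, so
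$\rho\int$ kills it. Thus $s$ is sent to $s\rho(u)=s$, and $\cS$ is a retract of a shift of
$\omega\otimes_RP$. Applying $D$ and (D2), $\cS$ is a retract of a shift of $\Hom_R(P,R)$. So it is
perfect.
\end{proof}

\section{Flag manifolds}\label{flags}

We now reduce Theorem \ref{main} to the construction of certain functions on the Weyl group. Let $V$
be the subgroup of elements of order at most $p$ in $T_G$. By Lannes' theory its inclusion in $G$
corresponds to a map $\nu\colon BV\to X$. Defining $X_E$ by means of $\nu$, we have
\begin{equation}\label{same}
H^*X_E\cong H^*BC_G(E)\qquad(E\le V),
\end{equation}
and the stabilizer of $\nu$ is the image $\bar W$ of $W_G$ in $\Aut(V)$.

\begin{Defi}
Let $i\colon BT\to X$ be a torus extending $\nu$. Let $G'$ be a compact connected Lie group, locally
isomorphic to $G$, with maximal torus $T$, Weyl group $W$ and $\dim C_{G'}(V)=\dim C_G(V)$. We say
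that $X$ is \emph{modelled on $G'$} if $W(X)=W$, the space $X_V$ is small, its Weyl group acts
faithfully on $L$, and its roots are the roots of $G'$ that vanish on $V$.
\end{Defi}

In this case each piece of $A_X^V$ is a bundle over $BT$ whose fiber is a union of copies of
$(S^2)^n$. By \eqref{weyl} the $T$-fixed points of these fibers give one section $\sigma_w$ for each
$w\in W$, with $\sigma_w^*s'=w^*s$. These sections detect $H^*(A_X^V;\Z_p)$. Let $\cF(X)$ be the
$\hat S$-algebra of functions $W\to\hat S$ of the form $w\mapsto\sigma_w^*y$ with
$y\in H^*(A_X;\Z_p)$. Thus $\cF(BG')=H_T^*(G'/T;\Z_p)$. It contains the class $\phi_{G'}$ of the base
point, whose value is the product of the positive roots at $w=1$ and zero elsewhere.

\begin{Prop}\label{reduce}
If $X$ is modelled on $G'$ and $\phi_{G'}\in\cF(X)$, then $X$ is $p$-compact with reflection group
$(W,L)$.
\end{Prop}
\begin{proof}
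Let $\Phi$ and $\Psi$ be the families of nonzero restrictions to $V$ of the positive roots of $G'$
and $G$. A class with values $\phi_{G'}$ reduces mod $p$ to a diagonal class of type $\Phi$. Theorem
\ref{criterion}, \eqref{same} and Symonds' theorem give
$$r+2n+2|\Phi_E|\ \ge\ -\reg H^*X_E\ \ge\ \dim C_G(E)=r+2n+2|\Psi_E| .$$
Take $E$ to be a hyperplane. Since $|\Phi|=|\Psi|$, every hyperplane occurs equally often as a kernel
in the two families. So equality holds for all $E$, and $X$ is $p$-compact. The torus $T$ is maximal
because it is maximal in $X_V$.
\end{proof}

Elements of $\cF(X)$ will come from the following two constructions.

(I) Let $a\in S$ be in the image of $H^*X$ and let $\tilde a\in\hat S$ lift it. Then
$\tilde a'-\tilde a$ is divisible by $p$ on $A_X$. So $w\mapsto(w^*\tilde a-\tilde a)/p$ lies in
$\cF(X)$. For $X=BG'$ and $a$ of positive degree, this class restricts to $\tilde a/p$ on $G'/T$.

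(II) Let $B$ be an Eilenberg--MacLane space in even degree, with maps $X\to B\leftarrow BG'$ that
agree on $BT$, and put $A_B=BT\times_BBT$. The two resulting sections $\sigma_w$ of $A_B$ are
homotopic, because $BT$ has no odd cohomology. If $y\in H^*(A_B;\Z_p)$ vanishes mod $p$ on $A_X$ and on
$A_{BG'}$, then $y/p$ defines the same element of $\cF(X)$ and of $\cF(BG')$.

To find classes vanishing on $A_X$, view a point of $A_B$ as a path in $B$ with both ends in $BT$.
The map $A_B\times(I,\partial I)\to(B,BT)$ induces an $H^*B$-linear map
$$\kappa\colon H^{m+1}(B,BT)\to H^mA_B,\qquad\kappa(\delta s)=\pm(s'-s).$$
On classes coming from $H^{m+1}(B,X)$ it factors through $H^m(A_B,A_X)$. The further restriction to
$H^m(\Omega B,\Omega X)$ is the cohomology suspension.

We also record a cochain computation. Let $(Y,F)$ be a pair with $H^*(F;\Z_p)$ torsion free. Suppose
that the image of $\zeta\in H^m(Y,F)$ in $H^mY$ lifts to $y\in H^m(Y;\Z_p)$. Then $y$ is represented by
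$z+pc$, with $z$ a relative cochain lifting $\zeta$. Taking coboundaries gives, mod $p$,
\begin{equation}\label{bock}
\delta\big((y|_F)/p\big)=-\beta\zeta .
\end{equation}

By Nakayama's lemma, homogeneous elements generate $\cF(BG')$ over $\hat S$ as soon as their
restrictions generate $H^*(G'/T)$. The next lemma restates known generators in the form we need.

\begin{Lem}\label{gens}
Let $K$ be simple and simply connected with maximal torus $T$, and let $q\in S^4$ be the restriction
of a generator of $H^4BK$. Then $H^*(K/T)$ is generated by $H^2(K/T)$ and the following classes.
\begin{enumerate}
\item For $p$ odd, $\tilde a/p$ with $a=P^1q$ and $a=P^3P^1q$.
\item For $p=2$, $\tilde a/2$ with $a=Sq^2q$, $Sq^4Sq^2q$ and $Sq^8Sq^4Sq^2q$. For a spin group of rank
$l\ge5$, also $\tilde a/2$ with $a$ an elementary symmetric function of the weights
$\varepsilon_1,\dots,\varepsilon_l$ of the vector representation.
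\item For $p=2$ and $K=E_8$, also any class of degree $30$ whose pullback to $K$ is congruent to
$x_{15}^2$ modulo the image of $H^*K(\Z,3)$. Here $x_{15}\in H^{15}E_8$ is indecomposable.
\end{enumerate}
\end{Lem}
\begin{proof}
If $K$ has no $p$-torsion, $H^2$ generates. For spin groups see \cite{TW}; in rank at most $4$ the
only further generator pulls back to $x_3^2$, where $x_3$ generates $H^3K$.

For exceptional groups, $H^*(K/T)/(H^2)$ embeds in $H^*K$ (\cite{K}, \cite[(3.7)]{DuZ}). By
\cite[Theorem 1]{DuZ} the image is generated by the classes $\beta\vartheta x_3$, where $\vartheta$
runs through the operations in (1) or (2), together with $x_{15}^2$ in case (3). Apply \eqref{bock} to
$(BT,K/T)$ and pull back to $(ET,K)$. This shows that $\widetilde{\vartheta q}/p$ pulls back to a
nonzero multiple of $\beta\vartheta x_3$. In case (3) the images of $H^*(K/T)$ and $H^*K(\Z,3)$ meet in
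the subalgebra generated by $x_3^2,x_5^2,x_9^2$. These are the three classes $\beta\vartheta x_3$.
\end{proof}

\section{Odd primes}\label{odd}

In this section $p$ is odd and $G$ is any compact connected Lie group. Let $\tilde G$ be the
universal cover of its derived group. The torus is constructed as in \cite{DMW2,N1}.

\begin{Lem}\label{oddtorus}
The space $X$ is modelled on some $G'$, with $W=W_G$ and $L[1/p]\cong L_G[1/p]$ as $W$-modules. If $G$
is simply connected or has trivial center, one can take $G'=G$.
\end{Lem}
\begin{proof}
No root vanishes on $V$, and $W_G$ acts faithfully on $V$. So $C_G(V)=T_G$. By \eqref{same},
$X_V\simeq BT$ for a torus $T$ with $L/p=V$. By \eqref{weyl}, $W(X)\cong W_G$, acting on $L$ by a lift
of its action on $V$.

The simple reflections act on $L$ as reflections $s_j(v)=v-\beta_j(v)b_j$, where $b_j$ and $\beta_j$
reduce to the simple coroots and roots of $G$. The product $\beta_j(b_k)\beta_k(b_j)$ is determined by
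the order of $s_js_k$, and both factors vanish when this order is $2$. The Dynkin diagram is a forest,
and each edge has a Cartan integer $-1$. So we can rescale the $b_j$ by units congruent to $1$ mod $p$
to make $(\beta_j(b_k))$ the Cartan matrix of $G$.

Let $L_0$ be the span of the $b_j$. Then $L/(L_0\oplus L^W)$ is a finite central subgroup of the
product of $\tilde G$ and a torus, and we let $G'$ be the quotient. In the two special cases the $b_j$
are a basis of $L$, or the $\beta_j$ a basis of $L^*$, because this is true mod $p$. So $L\cong L_G$.
\end{proof}

To compute $\pi_2X$ we need a fact about Lie groups.

\begin{Lem}\label{pairs}
The group $\pi_1(G)[p]\subset Z(\tilde G)$ is generated by commutators $[\tilde g,\tilde z]$ of elements
of $\tilde G$ whose images $g,z$ in $G$ have the following properties. The element $g$ has order $p$
and normalizes $T_G$, $z\in V^g$, $C_G(V^g)=T_G\rtimes\langle g\rangle$, and $\dim V^g>\rk L_G^g$.
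\end{Lem}
\begin{proof}
The support of an element is the set of simple factors of $\tilde G$ in which it is nontrivial. The
nontrivial elements $c\in\pi_1(G)[p]$ of minimal support generate. Fix one. Each factor in its support
is $SU(pk)$, or $E_6$ with $p=3$. These have Levi subgroups with derived groups $SU(p)^k$ and
$SU(3)^2$. So there is a Levi subgroup $M$ of $\tilde G$ with derived group $SU(p)^m$ that contains $c$
with all $m$ components nontrivial. By minimality, the kernel of $SU(p)^m\to G$ is $\langle c\rangle$.

In each factor $SU(p)$ let $\tilde z$ be the diagonal matrix $(1,\zeta,\dots,\zeta^{p-1})$, with
$\zeta=e^{2\pi i/p}$. Let $\tilde g$ be a nontrivial power of the cyclic shift in each factor, chosen
so that $[\tilde g,\tilde z]=c$. Then $L_G^g$ is the common kernel of the roots of $M$. These roots are
nonzero on $z$, so $z\notin L_G^g/p$.

Every other root takes a value $\pm1$ or $\pm2$ on $L_G^g$. For $SU(pk)$ use the difference of two
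blocks. For $E_6$ use the coroots of the $A_2$ orthogonal to $M$. So no root vanishes on $V^g$.

Suppose that $w\in W_G$ fixes $V^g$. It preserves the set of roots vanishing on $L_G^g/p$, which are
the roots of $M$. So it acts on $L_G^g$, trivially mod $p$ and hence trivially. Therefore $w\in W_M$.
As $w$ fixes $z$, we get $w(\tilde z)\in\tilde z\langle c\rangle$. The stabilizer of $\tilde z$ in $W_M$
is trivial, so $w\in\langle g\rangle$.
\end{proof}

\begin{Lem}\label{pitwo}
The map $L\to\pi_2X$ induces an isomorphism $L/L_0\cong\pi_2X$. The map $X\to K(\pi_2X,2)$ is an
isomorphism on $H^2$ and $H^3$.
\end{Lem}
\begin{proof}
Put $\pi'=L/L_0$, $\pi=\pi_2X$, $B=K(\pi,2)$ and $B'=K(\pi',2)$. The map $L\to\pi$ is $W$-invariant,
and $H^2X\cong(V^*)^W$. So $\pi'\to\pi$ is defined, onto, and an isomorphism mod $p$. Both $\pi'[p]$
and $\pi_1(G)[p]$ are the kernel of $L_0/p\to V$. Hence
$$\dim\pi'[p]\le\dim\pi[p]=\dim H^3B\le\dim H^3X=\dim\pi_1(G)[p]=\dim\pi'[p].$$
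So $H^3B\cong H^3X$ and $\pi'\to\pi$ has finite kernel. It remains to show that $\pi'[p]\to\pi[p]$ is
onto.

Take $g,z$ as in Lemma \ref{pairs} and put $E=V^g$. Restriction to $\langle z\rangle$ gives a map
$$\chi\colon\pi_1X_E\to\pi_1\map(B\langle z\rangle,B)=\pi[p].$$
Up to sign its dual is the K\"unneth component $H^3X\to H^2B\langle z\rangle\otimes H^1X_E$ of the
evaluation map. So it is the same for $X$ as for $BG$. For $BG$ the map $\chi$ sends the component of
$g$ to $[\tilde g,\tilde z]^{\pm1}$. Hence the images of the maps $\chi$ generate $\pi[p]$.

By \eqref{same}, $H^1X_E$ is one-dimensional with nonzero Bockstein. So
$\pi_0A_{X_E}=\pi_1X_E=\Z/p$. The section $\sigma_g$ lifts to $A_{X_E}$ and defines an element
$[\sigma_g]$ of this group. Its image under $\chi$ comes from $\pi'[p]$, because
$\sigma_g\colon BT\to A_B$ factors through $A_{B'}$. So it suffices to show that
$[\sigma_g]\ne[\sigma_1]$.

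For $v\in E$ with lift $\tilde v\in L$, the element $(g\tilde v-\tilde v)/p$ defines a class in
$\hat H^{-1}(\langle g\rangle;L)$. This class vanishes only for $v\in L^g/p$. Since $\dim E>\rk L^g$,
it is nonzero for some $v$. The group $\hat H^{-1}$ is the torsion subgroup of the coinvariants $L_g$
and is killed by $p$, so it embeds in $V_g$. Thus there is $a\in(V^*)^g$ with
$a((g\tilde v-\tilde v)/p)\ne0$.

As $C_G(E)$ is a split extension, $a$ comes from $H^2X_E$. So there is $y\in H^2(A_{X_E};\Z_p)$ with
$py=\tilde a'-\tilde a$. Then $\sigma_g^*y$ is nonzero on $E$, whereas $\sigma_1^*y=0$. The maps
$\sigma_g|_{BE}$ and $\sigma_1|_{BE}$ are orbit maps for the action of $BE$ on $A_{X_E}$. They are not
homotopic, so they lie in different components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $p$ odd]
By Lemma \ref{pitwo} we can use construction (II) with $B=K(\pi,2)$ and $\pi=L/L_0$. Here
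$A_B=K(L\oplus L_0,2)$, with projections $(v,y)\mapsto v+y$ and $(v,y)\mapsto v$. Let $N_X$ and $N'$ be
the kernels of the maps from $H^4A_B$ to $H^4A_X$ and $H^4A_{BG'}$. Let $k$ be the number of simple
factors of $\tilde G$.

The fiber of $A_{BG'}\to A_B$ is $\tilde G$. So $N'$ is spanned by $k$ transgressions, which restrict
on $K(L_0,2)$ to the forms $q$ of the simple factors. As no root vanishes on $V$, the sections
$\sigma_w$ detect $H^*A_{BG'}$. Hence $N_X\subset N'$. We claim that $\dim N_X\ge k$.

We have $H^4B=\Sym^2H^2X$ and $H^5B=H^2X\otimes H^3X$. So $\dim H^5(B,X)$ depends only on the ring
$H^*X$. Computing it for $BG$ gives $\dim H^4B\tilde G=k$. Also $H^4X\to S$ is injective: a class in
$H^4BG$ that vanishes on $BT_G$ vanishes on $B\tilde G$, so it lies in $\Sym^2H^2BG$, which embeds in
$S$. Therefore $H^5(B,X)$ embeds in $H^5(B,BT)$. It suffices to show that $\kappa$ is injective on the
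latter group.

The map $\kappa$ identifies $H^3(B,BT)$ with $(L_0/p)^*$. The projection to $H^3B$ is then restriction
to $\pi[p]=\ker(L_0/p\to V)$. Every element of $H^5(B,BT)$ has the form
$x=\delta s+\sum a_j\gamma_j$ with $a_j\in H^2B$ and $\gamma_j\in H^3(B,BT)$. As a polynomial on
$V\oplus L_0/p$,
$$\kappa(x)=\pm\big(s(v+y)-s(v)\big)+\textstyle\sum a_j(v)\gamma_j(y).$$
Suppose that $\kappa(x)=0$. Taking $y\in\pi[p]$ shows that $x$ maps to zero in $H^5B$. So we may write
$x=\delta s$. Then $s$ is invariant under translation by $L_0/p$, so it comes from $B$ and $x=0$. This
proves the claim, and $N_X=N'$.

All classes of $H^*A_B$ lift to $\Z_p$. Apply (II) to lifts of $P^1N'$ and $P^3P^1N'$. Together with
$H^2(A_B;\Z_p)$, the resulting elements generate $\cF(BG')$ by Lemma \ref{gens}. So
$\phi_{G'}\in\cF(X)$. Proposition \ref{reduce} and the classification give $X\simeq(BG')\pcom$. Lemma
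\ref{oddtorus} gives the cases in which $G'=G$.
\end{proof}

\section{The prime 2}\label{two}

In this section $p=2$ and $G$ is simply connected. Now $C_G(V)$ need not be a torus, and its
cohomology does not determine its classifying space. We shall use the action of $\bar W$ to recognize
it.

Write $G=G_C\times\prod G_j$. Here $G_C$ is the product of the symplectic factors, including $SU(2)$
and $Spin(5)$, and has rank $n$. The $G_j$ are the other simple factors. Accordingly
$$V=V_C\oplus V_N,\quad V_N=\bigoplus V_j,\qquad\bar W=\bar W_C\times\bar W_N,\quad
\bar W_N=\prod\bar W_j .$$
No root of $G_j$ vanishes on $V_j$, so $V_N=\sum_{w\in\bar W_N}(1-w)V$.

An element of $W_{G_j}$ that is trivial mod $2$ splits the coroot lattice orthogonally into its
$\pm1$-eigenlattices. This lattice is indecomposable, so the element is $\pm1$. Hence
$$C_G(V)=Sp(1)^n\times\prod K_j ,$$
where $K_j=T_{G_j}$ if $-1\notin W_{G_j}$. Otherwise $K_j$ is an extension of $\langle-1\rangle$ by
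$T_{G_j}$. We then let $x_j$ generate $H^1BK_j$, and we let $z_j\in V_j$ be the common square of the
elements outside the torus. When $K_j$ is a torus we put $x_j=0$ and $z_j=0$. Put
$Z_0=V_C\oplus\langle z_j\rangle_j$. This subgroup is fixed pointwise by $\bar W_N$.

A disconnected $K_j$ is a fiber product over $\Z/2$ of copies of $O(2)$ and, if $z_j\ne0$, one copy of
the torus normalizer in $Sp(1)$. The latter has cohomology $\F_2[x,y_4]/(x^3)$. Write $\F_2[x]$ for the
polynomial ring on the nonzero $x_j$. It follows that $H^*X_V$ is free over
$$P=\F_2[x]/(x_j^3:z_j\ne0).$$
Moreover $H^*X_V/(x)$ maps isomorphically onto the sub-Hopf algebra $U\subset H^*BV$ generated by all
fourth powers and by the squares of the degree one classes vanishing on $Z_0$.

\begin{Lem}\label{small}
The space $X_V$ is $2$-compact, with $\pi=\pi_1X_V$ dual to $H^1X_V$. Its identity component is the
product of $Sp(1)^n$ and a torus of rank $r-n$. The center $Z$ of $Sp(1)^n$ satisfies $Z\le Z_0$ and
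$V=Z\oplus V_N$.
\end{Lem}
\begin{proof}
We divide by the center, a device familiar from \cite{ABN}. Let $\bar X=(X_V)_{hBV}$. The map
$\bar X\to K(V,2)$ is $\bar W$-equivariant and gives classes $\iota_\lambda\in H^2\bar X$ for
$\lambda\in V^*$.

The Rothenberg--Steenrod spectral sequence for $H^*\bar X$ has
$E_2=\operatorname{Cotor}^{H^*BV}(\F_2,H^*X_V)$. Filter $H^*X_V$ by the powers of $(x)$. The associated
graded comodule is $P\otimes U$, with trivial coaction on $P$. By change of rings its
$\operatorname{Cotor}$ is $P\otimes\F_2[\iota,\eta]$. Here $\iota$ stands for a basis of the
$\iota_\lambda$, and $\eta$ for classes $Sq^1\iota_\mu$, where the $\mu$ restrict to a basis of $Z_0^*$.
All these generators are permanent cycles in both spectral sequences. Therefore
$$H^*\bar X=\F_2[x,\iota,\eta]/(\rho_j:z_j\ne0),\qquad\rho_j\equiv x_j^3\bmod(\iota,\eta),$$
and $Sq^1\iota_\lambda\in(x)$ when $\lambda$ vanishes on $Z_0$.

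The ideal $(x)$ is invariant under $\bar W$ and the Steenrod algebra. The quotient by it is the
polynomial algebra $\Sym(V^*\oplus J)$, where $J$, in degree $3$, is the quotient of $Z_0^*$ by the
linear terms of the $\rho_j$. So $\dim J\ge n$, with equality exactly when these linear terms are
independent.

We work in this quotient. The group $\bar W_N$ acts trivially on $J$. So for $y\in J$ the class
$Sq^2y\in V^*\otimes J$ lies in $(V^*)^{\bar W_N}\otimes J=V_N^\perp\otimes J$. Since $Sq^1J=0$,
$$y^2=Sq^1Sq^2y\in Sq^1(V_N^\perp)\cdot J .$$
In a polynomial algebra this forces $y\in Sq^1(V_N^\perp)$. As $\dim V_N^\perp=n$, the map
$Sq^1\colon V_N^\perp\to J$ is bijective and the linear terms are independent. So $H^*\bar X$ is
polynomial. Hence $\bar X$ and $X_V$ are $2$-compact.

Let $\tilde X_V$ be the covering of $X_V$ defined by $H^1X_V$. By the Gysin sequences of the factors
$K_j$, the group $\Tor^{\F_2[x]}(H^*X_V,\F_2)$ is concentrated in even total degrees and has the
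Poincar\'e series of $BC_G(V)^0$. So $H^*\tilde X_V$ has this Poincar\'e series. Thus $\tilde X_V$
classifies a connected $2$-compact group of rank $r$ in which $V$ is central. It is a product of copies
of $Sp(1)$ and a torus, and the Poincar\'e series shows that there are $n$ copies.

Its quotient by $V$ is the product of $SO(3)^n$ and a torus, and the classifying space of this quotient
has cohomology $\Sym(V^*\oplus J)$. Therefore $Z^\perp$ is the kernel of $Sq^1\colon V^*\to J$. This
kernel contains $Z_0^\perp$ and is a complement to $V_N^\perp$.
\end{proof}

Let $i\colon BT\to X_V\to X$ be given by a maximal torus, and put $W=W(X)$. Lemma \ref{small} gives a
$W$-invariant splitting $L=L^C\oplus L^N$, where $L^C$ is the lattice of $Sp(1)^n$ and
$L^N=\pi_2\tilde X_V$. The group $W$ acts on $L^C$ by signed permutations. The subgroup $L^N/2$ is an
invariant complement to $Z$, and $\bar W_N$ fixes $Z$. So $L^N/2=V_N$.

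\begin{Lem}\label{signs}
An element $g\in\pi$ acts on $L^N$ as $1-2\epsilon_g$. Here $\epsilon_g$ is a $W$-equivariant idempotent
which reduces to the projection onto the sum of the $V_j$ with $x_j(g)\ne0$. In particular the Weyl
group of $X_V$ acts faithfully on $L$.
\end{Lem}
\begin{proof}
The element $g$ has order at most $2$ and is trivial mod $2$, which gives the idempotent. It is
equivariant because $\bar W$ acts trivially on $H^1X_V$.

Let $\lambda\in V_j^*$ vanish on $z_j$. It is the restriction to the torus of the class $e=w_2$ of a
representation $K_j\to O(2)$, and $Sq^1e=x_je$. So $e$ lifts to the cohomology of $X_V$ with
coefficients in $\Z/4$ twisted by $x_j$. Restricting to $\tilde X_V$ gives
$\lambda\epsilon_g=x_j(g)\lambda$. Thus $\epsilon_g$ mod $2$ differs from the stated projection by an
equivariant map $V_N\to\langle z_j\rangle_j$. Such a map is zero, since $V_N$ has no coinvariants.
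\end{proof}

\begin{Lem}\label{refl}
The group $\bar W$ is generated by images of reflections in $W$.
\end{Lem}
\begin{proof}
We treat one simple factor of $G$ at a time. Suppose first that its classifying space has polynomial
cohomology. This covers $SU(m)$, $Sp(m)$, $Spin(m)$ for $m\le9$, and the exceptional groups of rank $2$
and $4$. Let $E$ be the part of $V$ lying in the other factors. Then $H^*X_V$ has finite projective
dimension over $H^*X_E$. So the fiber of $X_V\to X_E$ is $\F_2$-finite, and $X_E$ is $2$-compact.

The map $\pi_1X_V\to\pi_1X_E$ is onto, as it is injective on $H^1$. Hence $W(X_E)$ is generated by
$W(X_V)$ and the Weyl group of the identity component \cite[Proposition 3.8]{MN}. The latter is
generated by reflections, and \eqref{weyl} gives the claim for this factor.

The remaining factors $G_j$ are $E_6$, $E_7$, $E_8$ and the spin groups of rank $l\ge5$. Let $\alpha$ be
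a root of $G_j$, let $E\le V$ be its kernel, and put $C=C_{G_j}(E\cap V_j)$. Then for $k=1$ or $2$:
\begin{quote}
$C^0$ has derived group $SU(2)^k$, $\ \pi_0K_j\cong\pi_0C$, and the pointwise stabilizer $\bar W_E$ of
$E$ is $(\Z/2)^k$.
\end{quote}
In type $E$ we have $k=1$. Indeed the invariant quadratic form on $V_j$ has no nonzero singular vector
in its radical, so only one nontrivial isometry fixes a given hyperplane pointwise. For spin groups
$k=2$ when $\alpha=\varepsilon_1\pm\varepsilon_2$ and $k=1$ when $\alpha=\varepsilon_1$. To see this,
let $z$ generate the kernel of the vector representation. Then $V_j/\langle z\rangle$ is the even
weight subspace of $\F_2^l$. So an element of $\bar W_E$ can only permute the indices occurring in
$\alpha$. A sign change acts by $v\mapsto v+\lambda(v)z$ for some form $\lambda$, and fixes $E$ only if
$\lambda$ is $0$ or $\alpha$.

Let $\tilde X_E$ be the covering of $X_E$ defined by $H^1X_E\cong H^1X_V$. Since $H^*BC^0$ is even, the
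argument of Lemma \ref{small} shows that $H^*\tilde X_E$ is even, with the Poincar\'e series of
$BC_G(E)^0$. So $H^2(\tilde X_E;\Z_2)$ is free of rank $r-n-k$. The fiber of $BC_G(V)\to BC_G(E)$ is
$(S^2)^k$, so $H^m(X_E,X_V)=0$ for $m\le2$. The same holds for the coverings, as $\pi$ is a $2$-group.
Hence $H^2(\tilde X_E;\Z_2)$ embeds in $(L^N)^*$ with corank $k$.

The covering $\tilde X_E$ pulls back to the connected space $\tilde X_V$. So \eqref{weyl} exhibits
$W(\tilde X_E)$ as an extension of $\bar W_E$ by the sign changes of $L^C$. It acts on $L^C$ by sign
changes, because $\bar W_E$ fixes $Z$. So its subgroup acting trivially on $L^C$ maps isomorphically to
$\bar W_E$. This is a group $(\Z/2)^k$ acting faithfully and fixing a sublattice of corank $k$. It is
therefore generated by reflections. Finally, $\bar W_E$ contains the image of $s_\alpha$.
\end{proof}

\begin{Prop}\label{model}
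There is an isomorphism $(W,L)\cong(W_G,L_G)$ under which the lattice of each $G_j$ corresponds to a
summand of $L$ with reduction $V_j$. So $X$ is modelled on a copy $G'$ of $G$.
\end{Prop}
\begin{proof}
The subgroup generated by all reflections of $W$ is a product $W^C\times W^N$, acting on
$L^C\oplus L^N$. By Lemma \ref{refl} the factors map onto $\bar W_C$ and $\bar W_N$. The reflection
group $W^C$ consists of signed permutations and contains all sign changes. So it is a product of Weyl
groups of symplectic groups. Their ranks are determined by $n$ and by the product of symmetric groups
$\bar W_C$. Hence $W^C$ is the Weyl group of $G_C$.

By Nakayama's lemma $L^N=\sum_{w\in W^N}(1-w)L^N$. So $(W^N,L^N)$ is a product as in Section
\ref{dict}. Its reduction is a second product decomposition of $(\bar W_N,V_N)$, and the two
decompositions coincide. Indeed a transvection lies in one factor of any product decomposition, and
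noncommuting transvections lie in the same factor. Each of our factors contains a set of transvections,
connected under noncommutation, whose centers span its part of $V$. In the Lie case take the
reflections in the long roots, and for $DI(4)$ all transvections of $GL_3(\F_2)$.

The orders of the reduced groups are $(l+1)!$ for $A_l$, $2^{l-1}l!$ for $B_l$ and for $D_l$ with $l$
odd, and $2^{l-2}l!$ for $D_l$ with $l$ even. For $G_2$, $DI(4)$, $F_4$, $E_6$, $E_7$, $E_8$ they are
$6$, $168$, $576$, $51840$, $1451520$, $348364800$. So rank and order determine the type, except for
the pairs $(A_2,G_2)$ and $(D_l,B_l)$ with $l\ge3$ odd.

In each pair the larger Weyl group is generated by the smaller one and $-1$. Each $\epsilon_g$ is a
projection onto a sum of irreducible factors of $L^N$. So by Lemma \ref{signs} and \eqref{weyl}, $W$
contains $-1$ on the factor with reduction $V_j$ exactly when $-1\in W_{G_j}$. This settles the two
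pairs. It also shows that $W(X_V)\le W^C\times W^N$, so $W=W^C\times W^N$.
\end{proof}

One more lemma is needed for $E_8$.

\begin{Lem}\label{eight}
Let $T$ be the maximal torus of $E_8$, and let $F_0$ be the fiber of $BT\to BE_8\to K(\Z_2,4)$. Then
$H^*F_0$ is even through degree $31$. Every Weyl invariant $s\in S$ of positive degree at most $16$
vanishes on $F_0$.
\end{Lem}
\begin{proof}
The classes $q$, $Sq^2q$, $Sq^4Sq^2q$, $Sq^8Sq^4Sq^2q$ form a regular sequence \cite{Q}. They are the
transgressions of the polynomial generators $x_3,x_5,x_9,x_{17}$ of $H^*K(\Z,3)$. The squares of these
generators transgress to zero, and the next generator has degree $33$. This gives the first claim.

As polynomials the four classes have degrees $2,3,5,9$. They define a complete intersection of dimension
$4$ and degree $270$. It contains the $270$ maximal totally singular subspaces of $q$, so it is their
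reduced union. It is therefore enough to show that $s$ vanishes on each of these subspaces.

The Weyl group acts through $O_8^+(2)$. By Witt's theorem it permutes the subspaces transitively, and
the restriction of $s$ to each is $GL_4(\F_2)$-invariant. If it is nonzero, it is the Dickson invariant
of polynomial degree $8$. Then $s$, $Sq^8s$, $Sq^4Sq^8s$, $Sq^2Sq^4Sq^8s$ restrict to the four Dickson
invariants. With the first four classes they form a system of parameters for the ring of invariants.
The product of their degrees is $270\cdot8\cdot12\cdot14\cdot15=5443200$. This is impossible, because
it is less than $|O_8^+(2)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $p=2$]
Take $G'$ as in Proposition \ref{model}. We first check that the elements $a$ of Lemma \ref{gens}(2),
for the simple factors of $G'$, lie in the image of $H^*X$.

We have $H^3X=H^5X=0$, and $H^4X$ embeds in $S$. So $H^4(X;\Z_2)$ is a direct summand of
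$(\hat S^4)^W$. Both have rank equal to the number of simple factors, so they coincide. Thus the
integral form $q$ of each factor comes from $X$.

Next let $G_j$ be a spin group of rank $l\ge5$. The symmetric functions in its weights
$\varepsilon_1,\dots,\varepsilon_l\in V^*$ come from $H^*X\cong H^*BG$, as Stiefel--Whitney classes.
These weights vanish on $Z_0$, because $-1\in W_{G_j}$, when present, is represented by an involution
in the orthogonal group. So they vanish on $Z$, and they are forms on the corresponding factor of $G'$.
They make up an orbit of size $l$ in $V_j^*$, and there is only one such orbit. Indeed the other nonzero
orbits consist of subsets of size between $2$ and $l/2$ modulo complements, or of at least $2^{l-2}$
spin weights. So they are also the weights $\varepsilon_1,\dots,\varepsilon_l$ of $G'$.

Write $G'=G^{\rm I}\times G^{\rm II}$, where $G^{\rm I}=(E_8)^m$ and $G^{\rm II}$ has no factor $E_8$.
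Split $T$ and $W$ accordingly. By (I) and Lemma \ref{gens}, $\cF(X)$ contains the pullback of
$\phi_{G^{\rm II}}$ along $W\to W^{\rm II}$. It now suffices to find an element of $\cF(X)$ whose
restriction to $W^{\rm I}$ is $\phi_{G^{\rm I}}$, since the product of the two is $\phi_{G'}$.

Put $\hat G=G^{\rm I}\times T^{\rm II}$. We show that the restriction of $\cF(X)$ to $W^{\rm I}$
contains $\cF(B\hat G)$. In view of (I), only the generators of Lemma \ref{gens}(3) are missing. We use
(II), with $\hat G$ in place of $G'$ and $B=K(\Z_2^m,4)$. The maps to $B$ are given by the forms $q$ of
the factors $E_8$.

For such a factor $z_j=0$, so the projections $V\to V_j$ for $G$ and $G'$ agree. There is only one
nonzero invariant quadratic form on $V_j$. Hence $H^*B\to H^*X\cong H^*BG$ is the standard map. It has
the same kernel as $H^*B\to H^*BG^{\rm I}$.

Fix a factor $E_8$ and its class $x_{15}\in H^{15}G^{\rm I}$. We have $H^t(\Omega B,G^{\rm I})=0$ for
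$t\le15$. So $\delta x_{15}$ is the suspension of a class $h\in H^{17}(B,BG^{\rm I})$. By the previous
paragraph there is $h_X\in H^{17}(B,X)$ with the same image in $H^{17}B$. Therefore
$$\kappa(h_X)=\kappa(h)+s'-s\qquad\text{for some }s\in S^{16}.$$
The class $\kappa(h_X)$ vanishes on $A_X$, and $\kappa(h)$ vanishes on $A_{B\hat G}$. So both vanish on
$\sigma_w$ for $w\in W^{\rm I}$, and $s$ is $W^{\rm I}$-invariant. These sections detect
$H^*A_{B\hat G}$, since no root of $E_8$ vanishes on $V$. So $\kappa(h_X)$ also vanishes on
$A_{B\hat G}$.

By Lemma \ref{eight}, $H^{31}A_B=0$. So $Sq^{14}\kappa(h_X)$ lifts to a class $y\in H^{30}(A_B;\Z_2)$.
By (II), $y/2$ defines an element of $\cF(X)$ whose restriction to $W^{\rm I}$ lies in $\cF(B\hat G)$.

To identify it, restrict to the pair $(F_0^m,G^{\rm I}/T^{\rm I})$. By Lemma \ref{eight} the classes
$\kappa(h_X)$ and $\kappa(h)$ agree on $F_0^m$. There they are the image of a relative class $\zeta$
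which pulls back to $\delta x_{15}$ on $(\Omega B,G^{\rm I})$. By \eqref{bock},
$$\delta(y/2)=Sq^1Sq^{14}\zeta=Sq^{15}\zeta .$$
On $(\Omega B,G^{\rm I})$ the right side is $\delta(x_{15}^2)$. So the pullback of $y/2$ to $G^{\rm I}$
is congruent to $x_{15}^2$ modulo the image of $H^*\Omega B$. As in the proof of Lemma \ref{gens}, the
difference is a polynomial in the generators of type (2). So $y/2$ is the missing generator.

Thus $\phi_{G'}\in\cF(X)$. By Propositions \ref{reduce} and \ref{model}, $\Omega X$ is a $2$-compact
group with the reflection group of $G$. It is simply connected because $H^1X=H^2X=0$. The
classification gives $X\simeq BG^\wedge_2$.
\end{proof}

\section{$G$ as a loop space}\label{loop}

We return to ordinary spaces and deduce the integral statement.

\begin{proof}[Proof of Theorem \ref{genus}]
By Theorem \ref{main}, $X\pcom\simeq BG\pcom$ for every $p$. So $\Omega X$ is simply connected and of
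finite type, and its homology vanishes above degree $\dim G$. It is therefore homotopy equivalent to a
finite complex. Its rational cohomology is an exterior algebra with the Betti numbers of $G$. Hence $X$
and $BG$ are rationally the same product of Eilenberg--MacLane spaces. Together with the equivalences
at all primes, this says that $X$ lies in the adic genus of $BG$.
\end{proof}

\end{document}
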